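\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newcommand{\pf}{\noindent{\bf Proof.\ }}
\newcommand{\qed}{\hfill$\Box$\par\medskip}
\newcommand{\rk}{\refstepcounter{Thm}\medskip\noindent{\bf Remark \theThm}\ \ }
\newcommand{\C}{{\bf C}}
\newcommand{\R}{{\bf R}}
\newcommand{\PP}{{\bf P}}
\newcommand{\M}{{\cal M}}
\newcommand{\Mb}{\overline{\cal M}}
\newcommand{\Sb}{\overline S}
\newcommand{\OO}{{\cal O}}

\title{Reducible limits of large families of curves\\
and a Brill--Noether bound in every codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the closure of any subvariety of $\M_g$ of dimension $2g-1+n$ contains a curve of compact type with a chain of $n$ rational components. The gonality loci show that this is sharp. It follows that on the general curve of any subvariety of codimension $c$, the dimension of $G^r_d$ exceeds the Brill--Noether number by at most $\min\{rc,\,c(c+1)/2\}$. The coefficient $r$ and the quadratic order of growth are both optimal.
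\end{abstract}

\bigskip

Let $G^r_d(C)$ be the variety of linear series of degree $d$ and dimension $r$ on a smooth complex projective curve $C$ of genus $g$, and put
$$
\rho=g-(r+1)(g-d+r)\ .
$$
Griffiths and Harris \cite{GH} proved that $\dim G^r_d(C)\le\rho$ when $C$ is general in $\M_g$. How far can this fail when $C$ is only general in a subvariety of codimension $c$? In particular, how large can a component of the locus $\M^r_{g,d}$ of curves carrying a $g^r_d$ be when $\rho<0$?

Every such component has codimension at most $-\rho$ \cite{S}, and components with exactly this codimension exist in a wide range \cite{P}. Lower bounds valid for {\em all} components are scarce. The codimension is at least $2$ if $\rho\le-2$, by Eisenbud and Harris \cite{EH3}, and at least $3$ if $\rho\le-3$ and $g\ge12$, by Edidin \cite{E}. The other bounds we know in the literature come from the theory of pencils and plane curves \cite{AC}; see the introduction of \cite{P} for the state of the question. The difficulty is that degeneration methods need a suitable reducible curve in the closure of a subvariety about which only its dimension is known.

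Our first result, Theorem \ref{thm:chain}, supplies such a curve. Assume $g\ge3$.
\begin{quote}\em
If $Z\subset\M_g$ is an irreducible subvariety of dimension $2g-1+n$, $n\ge0$, then its closure contains a reducible curve of compact type with a chain of $n$ rational components.
\end{quote}
For $Z=\M_g$ this is the curve with $g$ elliptic tails used by Eisenbud and Harris. For the $k$-gonal locus no longer chain occurs.

The second result, Theorem \ref{thm:BN}, is a Brill--Noether bound with no restriction on the codimension.
\begin{quote}\em
If $C$ is a general curve of an irreducible subvariety of $\M_g$ of codimension $c$, then
\begin{equation}\label{main}
\dim G^r_d(C)\ \le\ \rho+\sum_{j=0}^{r-1}\max(c-j,0)\ .
\end{equation}
In particular, every component of $\M^r_{g,d}$ with $\rho<0$ has codimension at least $-\rho/r$, and at least $\sqrt{-2\rho}-\frac12$.
\end{quote}
This determines the growth of the best bound that is independent of the genus. For fixed $r$ it is $rc+O(1)$, and uniformly in $r$ it has order $c^2$ (Remark \ref{rk:sharp}).

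We do not settle the finer question of Harris \cite{H}, whether the dimension is exactly the expected one when $c$ is small compared with $g$. Ballico and Fontanari \cite{BF} showed that this fails when $c$ is about $g/2$.

The proof of the first result computes one intersection number in two ways. On the curves of $Z$ with two marked points $p,q$, we multiply the top Hodge class $\lambda_g$, the class of the locus where $p-q$ vanishes in the Jacobian, and a power of the cotangent class at $p$. The product is supported on curves with a long rational chain. It is also bounded below by the integral of a semipositive form, and the differential of the period map shows that this form is not zero.

Several ingredients are borrowed. Forcing subvarieties to meet the boundary goes back to Diaz \cite{D}. The support of tautological classes on curves with many rational components, and the role of $\lambda_g$, are due to Graber--Vakil \cite{GV} and Faber--Pandharipande \cite{FP}. The expression of the vanishing locus of $p-q$ by a power of the theta class is that of \cite{Ha,GZ}. Our rank computation follows the method of Andr\'e, Corvaja and Zannier for the Betti map \cite{ACZ}, and uses pencils of differentials as in \cite{PZ}. The limiting argument of section 3 is Tate's, in the geometric form used in \cite{YZ}.

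Section 1 collects the known facts that we need. Section 2 contains the rank computation, section 3 the positivity of the intersection number, and section 4 the degeneration theorem. Section 5 estimates limit linear series on the resulting curves. The bound (\ref{main}) and its consequences occupy section 6.

\section{Notation and background}

We work over $\C$ with $g\ge3$ and $r\ge1$. Chow groups have rational coefficients, and a variety of negative dimension is empty. A nodal curve is of {\em compact type} if its dual graph is a tree.

Fix an irreducible closed subvariety $Z\subset\M_g$ of codimension $c$, with closure $\overline Z$ in $\Mb_g$. Let $Z_2$ be the inverse image of $\overline Z$ in $\Mb_{g,2}$. It is irreducible, because the forgetful morphism is flat and its fibres over smooth curves are irreducible. Choose a smooth projective variety $\Sb$ carrying a family of stable two-pointed curves $(X,p,q)$ whose moduli map is generically finite onto $Z_2$. Thus $\dim\Sb=3g-1-c$. Let
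$$
S^\circ\subset S\subset\Sb
$$
be the open sets over which the curves are, respectively, smooth and of compact type.

Write $E$ for the Hodge bundle on $\Sb$, $\lambda_i=c_i(E)$, and $\psi$ for the class of the cotangent line at $p$. Let $\PP(E)$ be the bundle of rank one quotients and $h=c_1(\OO(1))$.

\medskip\noindent{\bf Facts:}
(a) The bundle $E$ and the class $\psi$ are nef (\cite{Fu}; \cite{ACG}, Ch.~XIV). Hence $h$ and $\lambda_1$ are nef. Since $c(E)c(E^*)=1$ \cite{M}, the direct image of $h^{2g-1}$ on $\Sb$ is $\lambda_g$.

(b) The class $\lambda_g$ annihilates every cycle supported on $\Sb-S$. Indeed, on a finite cover of such a subvariety, the residue at a non-separating node gives a trivial quotient of $E$. So there is a well-defined map
$$
\epsilon:A_g(S)\longrightarrow{\bf Q}\ ,\qquad
\epsilon(\gamma)=\deg(\lambda_g\cap\bar\gamma)\ ,
$$
where $\bar\gamma$ is any extension of $\gamma$ to $\Sb$. By the projection formula, $\epsilon$ is unchanged if $\Sb$ is blown up outside $S$.

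(c) The Jacobians form an abelian scheme $\pi:J\to S$. Let ${\cal T}$ be a symmetric, relatively very ample line bundle on $J$, trivial along the zero section. Then $[k]^*{\cal T}={\cal T}^{k^2}$, and $c_1({\cal T})^g$ is a rational multiple of the class of the zero section (\cite{DM}; see also \cite{GZ}).

(d) The section $\OO(p-q)$ over $S^\circ$ extends to a section $\sigma:S\to J$ \cite{Ha,GZ}, with the following values. Let $X_1,\ldots,X_l$ be the components on the path from $p$ to $q$, and let $p_i\ne q_i$ be the points where the path enters and leaves $X_i$. Then $\sigma$ is $\OO(p_i-q_i)$ on $X_i$ and is trivial on the other components. We put $\theta=\sigma^*c_1({\cal T})$.

(e) Let $T_1,\ldots,T_n$ be closed positive $(1,1)$-currents in nef classes on a compact K\"ahler manifold of dimension $n$, all smooth on a dense Zariski open set $U$. Then $\int_UT_1\wedge\ldots\wedge T_n$ is at most the intersection number of the classes. For K\"ahler classes this follows from \cite{BEGZ}, Theorem 1.16. The nef case follows by adding a small K\"ahler form to each current.

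\section{Periods and abelian integrals along a subvariety}

In this section and the next we assume that $c\le g-2$ and that the general curve of $Z$ is not hyperelliptic. We set $m=g-c$, so that $\dim S=2g+m-1$.

Let $C$ be a general curve of $Z$. The reduced inverse image $B$ of $Z$ in the base of a Kuranishi family of $C$ is smooth of codimension $c$. Let $N\subset H^0(2K_C)$ be its conormal space at the origin, and write $H=H^0(K_C)$.

\begin{Lemma}\label{lem:pencil}
There are non-zero $\omega,\omega'\in H$ with the following property. If $\alpha,\alpha'\in H$ and $\alpha\omega+\alpha'\omega'\in N$, then $\alpha'\in\C\omega$ and $\alpha\omega+\alpha'\omega'=0$.
\end{Lemma}

\pf
A bilinear map without zero divisors induces a finite morphism from the product of the two projective spaces, since the pull-back of $\OO(1)$ is ample. Apply this to $H\times H\to H^0(2K_C)$. The pairs with product in $N$ form a set of dimension at most $c-1<g-1$. Hence $N\cap\omega H=0$ for general $\omega$.

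Let $D$ be the divisor of such an $\omega$. The kernel of the restriction of $H^0(2K_C)$ to $D$ is $\omega H$. By the general position theorem (\cite{ACGH}, Ch.~III), $D$ is reduced and a non-zero element of $V=H/\C\omega$ vanishes at no more than $g-2$ of its $2g-2$ points. So $V\times V\to H^0(2K_C|_D)$ has no zero divisors either.

The pairs in $\PP^{g-2}\times\PP^{g-2}$ with product in $N|_D$ form a set of dimension at most $c-1<g-2$. Choose $\omega'$ whose class lies outside its first projection. If $\alpha\omega+\alpha'\omega'\in N$, restriction to $D$ gives $\alpha'\in\C\omega$. Then $\alpha\omega+\alpha'\omega'$ lies in $N\cap\omega H=0$.
\qed

Let ${\cal C}\to B$ be the family of curves, $\omega_1,\ldots,\omega_g$ a normalized basis of relative differentials, $\tau$ the period matrix and $Y={\rm Im}\,\tau$. Up to a non-zero constant factor, the differential of the period map is
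\begin{equation}\label{dtau}
d\tau_{ij}(\xi)=\langle\xi,\omega_i\omega_j\rangle\ ,\qquad \xi\in H^1(T_C)\ .
\end{equation}
On ${\cal C}^2={\cal C}\times_B{\cal C}$ we have the multivalued functions
$$
z=\Bigl(\int_q^p\omega_i\Bigr)_i\in\C^g\ ,\qquad b=Y^{-1}{\rm Im}\,z\in\R^g\ .
$$
Let $u,u'\in\C^g$ be the coordinate vectors of $\omega,\omega'$.

\begin{Lemma}\label{lem:rank}
At the points of a non-empty open subset of ${\cal C}^2$, the linear map
$$
\Phi(v)=\bigl(d\tau(v)u,\ dz(v)-d\tau(v)b\bigr)
$$
from the holomorphic tangent space to $\C^g\oplus\C^g$ is surjective.
\end{Lemma}

\pf
It suffices to find one such point on $C\times C$. Take $p_0\ne q_0$ with $\omega(p_0)\ne0$. Choose relative coordinates near these points, and a branch of $z$ near a small bidisc $W\ni(p_0,q_0)$. A tangent vector is then a triple $(\xi,x,y)$ with $\xi\in T_0B$ and $x,y\in\C$, and
\begin{equation}\label{dz}
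dz(\xi,x,y)=\ell(\xi)+x\,w(p)-y\,w(q)\ .
\end{equation}
Here $\ell$ is linear, and $w(p)$ is the vector of values of the $\omega_i$ at $p$ in the chosen coordinate.

First regard $b$ as an independent variable in $\C^g$. Put $b=su'$, multiply $x$ and $y$ by $s$, and divide the second component of $\Phi$ by $s$. As $s\to\infty$, the resulting map at $(p_0,q_0)$ tends to
$$
(\xi,x,y)\longmapsto\bigl(d\tau(\xi)u,\ x\,w(p_0)-y\,w(q_0)-d\tau(\xi)u'\bigr)\ .
$$
By (\ref{dtau}), a linear form vanishing on the image is a pair $\alpha,\alpha'\in H$ with
$$
\alpha\omega-\alpha'\omega'\in N\ ,\qquad \alpha'(p_0)=\alpha'(q_0)=0\ .
$$
Lemma \ref{lem:pencil} and $\omega(p_0)\ne0$ give $\alpha'=0$, and then $\alpha=0$. So the limit map is surjective. Hence some maximal minor $\Delta(p,q,b)$ of $\Phi$ is not identically zero. It is holomorphic in $(p,q)\in W$ and polynomial in $b$.

Now suppose that $\Delta$ vanishes on all of $W$ when $b$ has its actual value. The function
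$$
\Delta\Bigl(p,q,\ (2iY)^{-1}\bigl(z(p,q)-\overline{z(p',q')}\bigr)\Bigr)
$$
is holomorphic in $(p,q)$, antiholomorphic in $(p',q')$, and zero on the diagonal of $W\times W$. It therefore vanishes identically. Analytic continuation in $p'$ along loops in $C$ adds arbitrary periods to $z(p',q')$. So for each $(p,q)\in W$, the polynomial $\Delta(p,q,\cdot)$ vanishes on a translate of a lattice of rank $2g$ in $\C^g$. Such a set is Zariski dense, which is a contradiction.
\qed

We translate this lemma into a statement about three semipositive forms.

The Hodge norm on $E^*$ is, up to a constant, $\|\zeta\|^2={}^t\bar\zeta\,Y^{-1}\zeta$. Put $A=d\tau(v)/2i$. Direct differentiation shows that the Levi form of $\log\|\zeta\|^2$ on the total space of $E^*$ is
\begin{equation}\label{levi}
(v,\dot\zeta)\longmapsto
\frac{\|(\dot\zeta-AY^{-1}\zeta)^\perp\|^2+\|AY^{-1}\bar\zeta\|^2}{\|\zeta\|^2}\ ,
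\end{equation}
where $\perp$ denotes the component orthogonal to $\zeta$. Thus the Chern form $\eta$ of $\OO(1)$ on $\PP(E)$ is semipositive over $S^\circ$.

The Chern form $\nu$ of $\det E$ is a positive multiple of $v\mapsto{\rm tr}(Y^{-1}AY^{-1}\bar A)$. It is semipositive, and positive on every $v$ with $d\tau(v)\ne0$.

Finally, on the family of Jacobians over $B$, with fibre coordinate $z$ and $b=Y^{-1}{\rm Im}\,z$, there is the {\em Betti form}
$$
\beta=i\,{}^t(dz-d\tau\,b)\wedge Y^{-1}\overline{(dz-d\tau\,b)}\ .
$$
It is well defined, since $dz-d\tau\,b$ is invariant under translation by periods. It is semipositive and satisfies $[k]^*\beta=k^2\beta$.

\begin{Prop}\label{prop:form}
The semipositive form of top degree
$$
\eta^{2g-1}\wedge(\sigma^*\beta)^g\wedge\nu^{m-1}
$$
is positive at some point of $\PP(E)$ over $S^\circ$.
\end{Prop}

\pf
Choose a point as in Lemma \ref{lem:rank} at which $p\ne q$ and the curve is not hyperelliptic. We may also assume that a neighborhood of it is identified, together with the family of curves, with an open subset of $S^\circ$. Above it take the point of $\PP(E)$ given by $\zeta=Y\bar u$.

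By (\ref{levi}), the null space of $\eta$ projects isomorphically onto $\{v:d\tau(v)u=0\}$. So $\eta$ has rank $2g-1$ and $\sigma^*\beta$ has rank $g$. Their null spaces meet transversally, in a space which projects isomorphically onto $\ker\Phi$. This space has dimension $m-1$.

It remains to see that $\nu$ is positive definite on $\ker\Phi$. Let $v=(\xi,x,y)\in\ker\Phi$ have $d\tau(v)=0$. By (\ref{dtau}) and Noether's theorem, $\xi=0$. Then (\ref{dz}) gives $x\,w(p)=y\,w(q)$. The canonical map separates $p$ from $q$, so $x=y=0$.
\qed

\section{A positive intersection number}

The forms $\eta$ and $\nu$ extend to closed positive currents in the classes $h$ and $\lambda_1$. To see this, fix a point of $\Sb$, and integrate differentials only over small discs in the smooth locus, one in each component of the fibre. This shows that the Hodge metric on $E$ is locally bounded below by a continuous metric. The local potentials of $\eta$ and $\nu$ are therefore bounded above, and so extend as plurisubharmonic functions. The same holds on any blow-up of $\Sb$ outside $S$.

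We have not given $\theta$ a nef extension to $\Sb$. Instead we approximate it by nef classes on blow-ups.

\begin{Prop}\label{prop:positive}
$\epsilon(\theta^g\psi^{m-1}\cap[S])>0$.
\end{Prop}

\pf
Choose a line bundle $M$ on $S$ such that ${\cal T}\otimes\pi^*M$ embeds $J$ in a projective space. Let $\Omega$ be the Fubini--Study form. For $k\ge1$ put $\sigma_k=[k]\circ\sigma$. There is a smooth projective blow-up $\Sb_k\to\Sb$, an isomorphism over $S$, on which $\sigma_k$ extends to a morphism to the projective space. The pull-back $H_k$ of the hyperplane class is nef, and $H_k|_S=k^2\theta+c_1(M)$.

Consider the intersection number $I_k=h^{2g-1}H_k^g\psi^{m-1}$ on $\PP(E)$ over $\Sb_k$. By (a) and (b),
$$
I_k=\epsilon\bigl((k^2\theta+c_1(M))^g\psi^{m-1}\cap[S]\bigr)\ .
$$
The number in the statement is thus the limit of $k^{-2g}I_k$, and it suffices to bound this sequence below by a positive constant.

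Put $a=g(g+1)/2$. The Wronskian at $p$ of a basis of $E$ is a section of a line bundle of class $a\psi-\lambda_1$. It is not identically zero, because the general $p$ is not a Weierstrass point. Now
$$
(a\psi)^{m-1}-\lambda_1^{m-1}=(a\psi-\lambda_1)\sum_{i+j=m-2}(a\psi)^i\lambda_1^j\ ,
$$
and a product of nef classes is non-negative on an effective divisor. Hence
\begin{equation}\label{wronski}
a^{m-1}I_k\ \ge\ h^{2g-1}H_k^g\lambda_1^{m-1}\ .
\end{equation}

Let $U\subset S^\circ$ be a small relatively compact neighborhood of the image of the point found in Proposition \ref{prop:form}. Since $\pi^{-1}(\overline U)$ is compact, there is $\delta>0$ with $\Omega\ge\delta\beta$ on it. Therefore
$$
\sigma_k^*\Omega\ \ge\ \delta k^2\,\sigma^*\beta\qquad\mbox{on }U\ .
$$
By (e), the right-hand side of (\ref{wronski}) is at least
$$
\delta^gk^{2g}\int_{\PP(E)|_U}\eta^{2g-1}\wedge(\sigma^*\beta)^g\wedge\nu^{m-1}\ .
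$$
The integral is positive and independent of $k$.
\qed

\section{Rational chains in the boundary}

For $j\ge1$ let $K_j\subset S$ be the locus where the path from $p$ to $q$ has at least $j$ components, all of them rational. This condition is preserved by specialization, so $K_j$ is closed in $S$.

\begin{Lemma}\label{lem:support}
For every $j\ge1$, the class $\theta^g\psi^{j-1}\cap[S]$ is represented by a cycle on $K_j$.
\end{Lemma}

\pf
The difference of two distinct points on a smooth curve is principal only in genus $0$. So (d) shows that $K_1$ is the set where $\sigma$ meets the zero section. By (c), $\theta^g\cap[S]$ is a multiple of the Gysin pull-back of the zero section by $\sigma$, and this is supported on $K_1$.

For the inductive step we show that, if $V\subset K_j$ is closed and irreducible, then $\psi\cap[V]$ is represented on $K_{j+1}$. This is clear if $V\subset K_{j+1}$. Otherwise the path in the general curve of $V$ has exactly $j$ components. Let the first of them have $t\ge3$ special points, among them $p$, the exit point $q_1$, and a third point $x$.

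The gluing morphism for the dual graph of this curve is finite and representable. After replacing $V$ by a finite cover, the first component therefore defines a morphism $V\to\Mb_{0,t}$, and $\psi$ is the pull-back of the cotangent class at $p$. On $\Mb_{0,t}$ this class is the sum of the boundary divisors which separate $p$ from $\{q_1,x\}$. (For $t=3$ the sum is empty.) Over each of these divisors the path acquires at least one more rational component, so its inverse image lies over $K_{j+1}$.
\qed

We now drop the assumptions made at the beginning of section 2.

\begin{Thm}\label{thm:chain}
Let $Z\subset\M_g$ be an irreducible subvariety of codimension $c$, and let $m=\max(g-c,1)$. Then $Z_2$ contains a curve $(X,p,q)$ of compact type in which the path from $p$ to $q$ consists of at least $m$ components, all rational.

In particular, if $\dim Z=2g-1+n$ with $n\ge0$, then $\overline Z$ contains a reducible curve of compact type with a chain of $n$ rational components.
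\end{Thm}

\pf
If $c\ge g-1$, attach a rational component containing $p$ and $q$ to any curve of $Z$.

If $c\le g-2$ and the general curve of $Z$ is hyperelliptic, then $Z$ is the hyperelliptic locus and $m=2$. Its closure contains the union of an elliptic curve and a hyperelliptic curve of genus $g-1$, attached at a Weierstrass point. Insert at the node a chain of two rational curves, one carrying $p$ and the other $q$.

In all remaining cases Proposition \ref{prop:positive} applies, so $\theta^g\psi^{m-1}\cap[S]\ne0$. By Lemma \ref{lem:support}, $K_m$ is not empty.

For the last assertion, $m=n+2$. By stability, each component of the path meets at least one {\em tail}, that is, a connected component of the closure of the complement of the path. Each tail has positive genus, since it has no marked point. Forgetting $p$ and $q$ contracts at most the two end components of the path, and leaves at least two tails.
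\qed

\section{Limit linear series on curves with many tails}

We use the theory of \cite{EH2}. A $g^r_d$ on a smooth curve has at each point $x$ a vanishing sequence $a_0(x)<\ldots<a_r(x)$ and a weight $w(x)=\sum_i(a_i(x)-i)$. On $\PP^1$, Pl\"ucker's formula says that the weights add up to $(r+1)(d-r)$.

A {\em limit $g^r_d$} on a curve of compact type will mean a crude limit series. This is a $g^r_d$ on each component, such that
\begin{equation}\label{compat}
a^Y_i(y)+a^{Y'}_{r-i}(y)\ge d\qquad(0\le i\le r)
\end{equation}
whenever components $Y$ and $Y'$ meet at $y$.

Suppose that a pointed curve $(X,p)$ of compact type is a limit of smooth pointed curves carrying a $g^r_d$ of weight at least $e$ at the marked point. Then $X$ carries a limit $g^r_d$ with $w(p)\ge e$, possibly after chains of rational curves are inserted at its nodes (\cite{EH2}, \S2).

The next lemma is Clifford's theorem for limit series. It is known, but we include a proof in the form we need.

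\begin{Lemma}\label{lem:clifford}
Let $T$ be a curve of compact type of genus $\gamma\ge0$ with a limit $g^r_d$, $r\ge0$, and let $x$ be a smooth point. Then
$$
a_{r-j}(x)\le d-j-\min(j,\gamma)\qquad(0\le j\le r)\ .
$$
\end{Lemma}

\pf
Call this assertion $B(T)$. Let $A(T)$ be the assertion that every limit $g^r_d$ on $T$ has $d\ge r+\min(r,\gamma)$. Both are meant for all $r$ and $d$.

We first show that $A(T)$ implies $B(T)$. Put $a=a_{r-j}(x)$. For each component $Y$ let $x_Y$ be $x$ if $x\in Y$, and otherwise the node of $Y$ leading towards $x$. We choose on each $Y$ a $(j+1)$-dimensional space of sections of the given series, all vanishing to order at least $a$ at $x_Y$.

On the component of $x$ there is exactly one such space. Suppose the space on $Y$ is chosen, and let $Y'$ meet $Y$ at $y=x_{Y'}$. The orders at $y$ of the chosen space are $a_i^Y(y)$ for $i$ in some set $I$ of $j+1$ indices, and they are at most $d-a$. On $Y'$ take the span of sections with orders $a^{Y'}_{r-i}(y)$, $i\in I$. By (\ref{compat}) these orders are at least $a$, as required.

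Removing the base divisor $a\,x_Y$ on each $Y$ now gives a limit $g^j_{d-a}$. Then $A(T)$ yields $d-a\ge j+\min(j,\gamma)$, which is $B(T)$.

We prove $A(T)$ by induction on the number of components. For smooth $T$ it follows from the theorems of Clifford and Riemann--Roch. Otherwise cut $T$ at a node into curves $T_1,T_2$ of genera $\gamma_1,\gamma_2$. Then (\ref{compat}), $B(T_1)$ and $B(T_2)$ give
$$
d\ \ge\ r+\min(j,\gamma_1)+\min(r-j,\gamma_2)\qquad(0\le j\le r)\ .
$$
Taking $j=\min(r,\gamma_1)$ gives $A(T)$.
\qed

For elliptic tails, the following is the count of cusps made in \cite{EH1}.

\begin{Prop}\label{prop:plucker}
Let $X$ be a curve of compact type of genus $g$, and let $R\subset X$ be a connected union of rational components. Let $g_1,\ldots,g_s$ be the genera of the connected components of $\overline{X-R}$, and let $p\in R$ be a smooth point of $X$. Then every limit $g^r_d$ on $X$ satisfies
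$$
w(p)\ \le\ \rho+\sum_{j=1}^r\sum_{i=1}^s\max(g_i-j,0)\ .
$$
\end{Prop}

\pf
The $i$th connected component of $\overline{X-R}$ meets $R$ in a single point. By Lemma \ref{lem:clifford} and (\ref{compat}), the vanishing sequence on $R$ at this point has $a_j\ge j+\min(j,g_i)$. Its weight is thus at least $\sum_{j=1}^r\min(j,g_i)$.

At a node of $R$, the two weights add up to at least $(r+1)(d-r)$, again by (\ref{compat}). Now add Pl\"ucker's formula over the components of $R$. There is one more component than there are nodes, so
$$
w(p)+\sum_{j=1}^r\sum_{i=1}^s\min(j,g_i)\ \le\ (r+1)(d-r)=\rho+rg\ .
$$
Since $\sum_ig_i=g$, this is the assertion.
\qed

\rk
Theorem \ref{thm:chain} is sharp for every even $n$. Indeed, let $Z$ be the $k$-gonal locus, $2\le k\le g/2+1$. Its dimension is $2g-1+n$ with $n=2k-4$. A chain of $n+1$ rational components in a stable curve of compact type has at least $n+3=2k-1$ tails, all of positive genus. But the last displayed inequality, with $r=1$ and $d=k$, allows at most $2k-2$ such tails.

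\section{The Brill--Noether bound}

It remains to convert the dimension of $G^r_d(C)$ into ramification at a point. This is a standard consequence of the ampleness theorem of Fulton and Lazarsfeld \cite{FL}.

\begin{Lemma}\label{lem:weight}
Let $C$ be a smooth curve with $\dim G^r_d(C)\ge e\ge0$. Then for every $p\in C$ there is a $g^r_d$ with $w(p)\ge e$.
\end{Lemma}

\pf
Normalize the Poincar\'e bundle ${\cal L}$ to be trivial along $p$, and let ${\cal V}$ be the tautological bundle of rank $r+1$ on $G^r_d(C)$. For large $l$, the direct image of ${\cal L}(lp)$ on ${\rm Pic}^d(C)$ has ample dual (\cite{FL}; \cite{ACGH}, Ch.~VII, \S2). The variety $G^r_d(C)$ is closed in its Grassmann bundle of subspaces, so $\det{\cal V}^*$ is ample.

Let $G\subset G^r_d(C)$ be closed and irreducible of positive dimension, and let $(a_i)$ be the vanishing sequence at $p$ of its general member. The jets of ${\cal L}$ at $p$ are filtered by order of vanishing, with trivial quotients. So the determinant of the Taylor coefficients of orders $a_0,\ldots,a_r$ is a well-defined section of $\det{\cal V}^*$ on $G$. It vanishes exactly where the weight exceeds its general value. By ampleness, this happens on a non-empty divisor of $G$.

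Start with a component of dimension at least $e$ and apply this $e$ times.
\qed

\begin{Thm}\label{thm:BN}
Let $C$ be a general curve of an irreducible subvariety $Z\subset\M_g$ of codimension $c$. Then
$$
\dim G^r_d(C)\ \le\ \rho+\sum_{j=0}^{r-1}\max(c-j,0)\ \le\ \rho+\min\Bigl\{rc,\ \frac{c(c+1)}2\Bigr\}\ .
$$
\end{Thm}

\pf
Suppose $\dim G^r_d(C)=e\ge0$. By semicontinuity and Lemma \ref{lem:weight}, every curve of $Z$ has, at each of its points, a $g^r_d$ of weight at least $e$.

Let $(X,p,q)$ be the curve given by Theorem \ref{thm:chain}. After inserting rational chains, it carries a limit $g^r_d$ with $w(p)\ge e$. Let $R$ be the path from $p$ to $q$, which is still rational. Its tails have positive genera $g_1,\ldots,g_s$, and $s\ge g-c$. Hence $\sum_i(g_i-1)\le c$. For $j\ge1$ it follows that
$$
\sum_i\max(g_i-j,0)\ \le\ \max(c-j+1,0)\ ,
$$
because the left side, if positive, is at most $\sum_i(g_i-1)-(j-1)$. Proposition \ref{prop:plucker} now gives the first inequality, and the second is immediate.
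\qed

\begin{Cor}
If $\rho<0$, every irreducible component of $\M^r_{g,d}$ has codimension at least
$$
\max\Bigl\{\frac{-\rho}{r}\ ,\ \sqrt{-2\rho}-\frac12\Bigr\}
$$
in $\M_g$. In particular, $\dim\M^r_{g,d}\le 2g-3+(r+1)(d-r)/r$.
\end{Cor}

\pf
On the general curve of a component of codimension $c$, the variety $G^r_d$ is not empty. So $-\rho\le rc$ and $-2\rho\le c(c+1)$. The last statement follows from $\rho+rg=(r+1)(d-r)$.
\qed

\begin{Cor}
Let ${\cal H}$ be a component of the Hilbert scheme of smooth irreducible non-degenerate curves of degree $d$ and genus $g$ in $\PP^r$, whose image in $\M_g$ has codimension $c$. Then $\dim{\cal H}$ exceeds the expected dimension $(r+1)d-(r-3)(g-1)$ by at most $\min\{(r-1)c,\ c(c-1)/2\}$.
\end{Cor}

\pf
The expected dimension equals $3g-3+\rho+\dim PGL_{r+1}$. If $C$ is general in the image, then
$$
\dim{\cal H}\ \le\ 3g-3-c+\dim G^r_d(C)+\dim PGL_{r+1}\ .
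$$
By Theorem \ref{thm:BN}, the excess is at most $\sum_{j=1}^{r-1}\max(c-j,0)$.
\qed

\rk\label{rk:sharp}
Let $\delta(c,r)$ be the largest value of $\dim G^r_d(C)-\rho$, taken over all $g$, $d$ and all $Z$ of codimension $c$ whose general curve $C$ has a $g^r_d$. The hyperelliptic curves of genus $c+2$ form a subvariety of codimension $c$. For $r\le c$ they carry a $g^r_{2r}$, with $\rho=-r(c+1-r)$. Together with Theorem \ref{thm:BN}, this gives
$$
rc-r(r-1)\ \le\ \delta(c,r)\ \le\ rc-\frac{r(r-1)}2\qquad(1\le r\le c)
$$
and
$$
\Bigl\lfloor\frac{(c+1)^2}4\Bigr\rfloor\ \le\ \max_r\,\delta(c,r)\ \le\ \frac{c(c+1)}2\ .
$$
So neither the coefficient $r$ nor the exponent $2$ can be lowered in a bound that does not involve the genus.

\end{document}
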